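# Operator limits of β-ensembles at regular and critical soft edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Jacobi matrix of a one-cut β-ensemble with real analytic potential has a universal norm-resolvent limit at the spectral edge, for every β > 0. Neither convexity nor regularity of the equilibrium density is assumed. At a square-root edge the limit is the stochastic Airy operator. At a critical edge it is a random Schrödinger operator with an inverse-square singularity. We compute the tail of its lowest eigenvalue and deduce that the conjecture of Krishnapur, Rider and Virág on critical edges is false.

## 1. Introduction and results

Let $\lambda_1,\dots,\lambda_n$ have joint density proportional to
$$e^{-\beta n\sum_i V(\lambda_i)}\prod_{i<j}|\lambda_i-\lambda_j|^\beta .$$
Let $T_n$ be the Jacobi matrix whose spectral measure has atoms $\lambda_i$ and Dirichlet$(\beta/2,\dots,\beta/2)$ weights, independent of the atoms.

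### Previous results

For quadratic $V$, Ramírez, Rider and Virág [RRV] proved that $T_n$, rescaled at its upper edge, converges to the stochastic Airy operator
$$\mathrm{SAO}_\beta=-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}W'(x).$$
Krishnapur, Rider and Virág [KRV] extended this to uniformly convex polynomials. Kwak [Kw] recently obtained sharp rates for that class, and the same limit for tridiagonalized Wigner matrices.

For eigenvalues alone, edge universality is known without convexity when the equilibrium measure is regular [BEY, BFG, Be]. The optimal local law of [BMP] also assumes regularity. For rational β, the limiting process is characterized by its loop equations [BH].

At a *critical* edge the equilibrium density vanishes with exponent $2k+\frac12$, where $k\ge1$. For $\beta=2$ the eigenvalue limits were found by Riemann–Hilbert methods [CV, CIK]. For general β, [KRV] conjectured that the operator limit is
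$$\mathcal S_{\beta,k}=-\frac{d^2}{dx^2}+x^{\frac1{2k+1}}+\frac2{\sqrt\beta}\,x^{-\frac k{2k+1}}W'(x).$$
To my knowledge, even the existence of an eigenvalue limit at a critical edge was open for general β.

### New results

Let $\mu$ be the equilibrium measure. Let
$$\phi(x)=V(x)-\int\log|x-t|\,d\mu(t)-\text{const}$$
be the effective potential, normalized to vanish on the support of $\mu$. Our only hypothesis is the following.

**(H)** $V$ is real analytic on $\mathbb R$, and $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. The support of $\mu$ is an interval $[\mathcal E-4b,\mathcal E]$, and $\phi>0$ outside it.

Under (H), the density of $\mu$ is asymptotic to $\frac\kappa\pi(\mathcal E-t)^\alpha$ as $t\uparrow\mathcal E$. Here $\kappa>0$ and $\alpha=2k+\frac12$ for an integer $k\ge0$, the *order* of the edge [DKM, KM]. The density may also vanish in the interior, and the other edge may have any order. Put
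$$H_n=(\kappa n)^{\frac2{4k+3}}(\mathcal E-T_n),\qquad h=b^{-1/2}(\kappa n)^{-\frac1{4k+3}} .$$
As in [KRV], embed $\mathbb R^n$ in $L^2(\mathbb R_+)$ by $e_j=h^{-1/2}\mathbf 1_{[(j-1)h,jh)}$. Let $\Lambda^n_1<\dots<\Lambda^n_n$ be the eigenvalues of $H_n$, and let $f_{n,i}$ be the unit eigenvectors with positive first coordinate.

**Theorem 1.** For every $\beta>0$ and $k\ge0$ there is a random self-adjoint operator $\mathcal H_{\beta,k}$ on $L^2(\mathbb R_+)$, with eigenvalues $\Lambda_1<\Lambda_2<\cdots\to\infty$ and orthonormal eigenbasis $(f_i)$, such that the following hold.

**(a)** For every $V$ satisfying (H) with upper edge of order $k$, there is a coupling in which, almost surely, $\Lambda_i^n\to\Lambda_i$ and $f_{n,i}\to f_i$ in $L^2$ for all $i$. In particular $H_n\to\mathcal H_{\beta,k}$ in the norm-resolvent sense.

**(b)** $\mathcal H_{\beta,0}=\mathrm{SAO}_\beta$.

**(c)** For $k\ge1$, $\mathcal H_{\beta,k}$ is the closure of
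$$-\frac{d^2}{dx^2}+\frac{2k(2k+1)}{x^2}+q(x)\quad\text{on }C_c^\infty(0,\infty),$$
where $q$ is a random function in $C^1[0,\infty)$.

**(d)** As $t\to\infty$,
$$\log\mathbb P(\Lambda_1<-t)\sim-\frac{2\beta}{4k+3}\,t^{(4k+3)/2}.$$

The law of $(\Lambda_i)$ is the unique Gibbs state of Section 5. The potential $q$ is given in terms of the spectral data by (10) and (12).

For $k=0$, the theorem removes the convexity and polynomial assumptions from the main theorem of [KRV]. For $k\ge1$, it gives existence and universality of both the eigenvalue limit and the operator limit for all β. We do not treat multi-cut supports or rates of convergence.

**Corollary 2.** Let $\beta>0$, and let $V$ satisfy (H) with $k\ge1$. No increasing affine rescalings of $\mathcal E-\lambda_{\max}(T_n)$ converge in law to the bottom of the spectrum of $\mathcal S_{\beta,k}$. Thus the conjecture of [KRV] fails for every β and every $k\ge1$.

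*Proof.* The quadratic form of $\mathcal S_{\beta,k}$ at a fixed unit vector in $C_c^\infty(0,\infty)$ is a nondegenerate Gaussian. So for large $t$, the bottom of the spectrum is below $-t$ with probability at least $e^{-Ct^2}$. If it were a limit as stated, then by (a) and convergence of types it would be distributed as an increasing affine image of $\Lambda_1$. This contradicts (d), since $(4k+3)/2>2$.

Every $k$ occurs. Let $V'$ be the polynomial part of $\pi c\,z^{2k}\sqrt{z(z-4)}$, where $c$ makes $c\,x^{2k}\sqrt{x(4-x)}$ a probability density on $[0,4]$. For this density, $\phi'=0$ on $[0,4]$, $\phi'<0$ to its left and $\phi'>0$ to its right. Hence $V(-x)$ satisfies (H) with upper edge of order $k$. ∎

### Method

Unlike [KRV], we work with the spectral measure and never use the joint law of the matrix entries.

Sections 3 and 4 prove rigidity. We combine Johansson's change of variables [J] with a blow-up and Liouville argument of the kind used in elliptic regularity [S].

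Section 5 proves uniqueness of the limiting point process. We condition on distant particles, as in [BEY], and apply the Holley–Preston inequality [P] after a rational deformation of the line.

Sections 6–8 recover the operator. They use limits of polynomial spaces, in the spirit of [L], and the Gelfand–Levitan equation [GL].

## 2. Preliminaries

Change variables to $x=(\mathcal E-\lambda)/b$, keeping the names $V,\mu,\phi$. The support is now $[0,4]$, the edge of interest is $0$, and the particles are $x_i=h^2\Lambda_i^n$. Write $\langle t\rangle=1+|t|$.

Let
$$y(z)=\int\frac{d\mu(t)}{z-t}-V'(z).$$
By [DKM, KM], $y/\sqrt{z(z-4)}$ is analytic near $[0,4]$. We have $y(x+i0)=-i\pi\mu'(x)$ on $[0,4]$, and $y=-\phi'$ on the rest of $\mathbb R$. Let $Z\subset[0,4]$ be the finite zero set of the density $\mu'$, and let $\alpha_c$ be the vanishing exponent at $c\in Z$. It is an even integer in the interior, and an even integer plus $\frac12$ at the endpoints.

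The empirical measure converges to $\mu$, and under (H) the extreme particles converge to the endpoints [BG, Theorem 1.1 and Proposition 2.1]. So there are $d_n\to0$ for which the event
$$\mathcal A_n=\Big\{\text{all }x_i\in[-d_n,4+d_n],\ \ \sup_x\big|\tfrac1n\#\{x_i\le x\}-\mu(-\infty,x]\big|\le d_n\Big\}$$
has probability tending to one.

On the edge scale, put
$$\rho_n(t)=nh^2\mu'(h^2t),\qquad \phi_n(t)=n\phi(h^2t),\qquad \nu_n=\sum_i\delta_{\Lambda^n_i}-\rho_n .$$
We identify densities with measures. Then $\rho_n(t)\le Ct_+^\alpha$, and locally uniformly on $\mathbb R$,
$$\rho_n\to\rho,\quad \phi_n\to\phi_*,\qquad\text{where}\quad\rho(t)=\frac{t_+^\alpha}\pi,\quad \phi_*(z)=\frac{\operatorname{Re}(-z)^{\alpha+1}}{\alpha+1}.$$
Moreover $\phi_n/\phi_*\to1$ uniformly on $[-d_nh^{-2},0)$, and $\Delta\phi_*=-2\pi\rho$ on $\mathbb C$.

We use two standard facts from complex analysis.

**(A)** If $F$ is analytic near the disc $|\zeta|\le R$, a bound for $|\operatorname{Im}\zeta|^m|F|$ on the boundary circle bounds $F$ inside. This is the maximum principle for $(\zeta^2-R^2)^mF$.

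**(B)** A function analytic above a real interval and bounded by $C(\operatorname{Im}\zeta)^{-m}$ has a distributional boundary value, bounded in terms of $C$ and $m$. Under a uniform bound of this kind, locally uniform convergence implies convergence of boundary values. If the boundary value is real, the function continues analytically by reflection [Hö, §3.1].

## 3. Rigidity

Let $M_n$ be the least number such that
$$|\nu_n(I)|\le M_nX^{1/4}\quad\text{for all }X\ge1\text{ and all intervals }I\subset[-X,X].\tag{1}$$

**Proposition 3.** $\mathbb P(M_n>u,\ \mathcal A_n)\le Ce^{-cu^2}$, uniformly in $n$ and $u\ge0$.

For $z$ with $\eta=\operatorname{Im}z>0$, define
$$Y(z)=\sum_i\frac1{z-x_i}-nV'(z),\qquad g(z)=\sum_i\frac1{z-x_i}-n\int\frac{d\mu(t)}{z-t}.$$
Thus $Y=ny+g$ wherever $V$ is defined. Also define
$$p(z)=\prod_{c\in Z}(1\wedge|z-c|)^{\alpha_c},\qquad r(z)=\prod_{c\in Z}(1\wedge|z-c|),\qquad w=(npr)^\varepsilon+(np\eta)^{-\varepsilon}.$$
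Fix $\varepsilon>0$ so small that $\theta=\varepsilon\sum_c(\alpha_c+1)$ satisfies $(2+\alpha)\theta\le\frac14$.

Since $r\ge c(1\wedge\eta)$, the weight $w$ is bounded below by a positive constant. Also $|\nabla\log w|\le\theta/\eta$. Integrating along hyperbolic geodesics gives
$$w(x+\eta\zeta)\le w(x+i\eta)\Big(\frac{1+|\zeta|^2}{\operatorname{Im}\zeta}\Big)^\theta .\tag{2}$$

### 3.1. An approximate loop equation

Choose a dyadic $\eta_0<1$ such that $V$ is analytic within distance $10\eta_0$ of $[-1,5]$. Let $\mathcal D$ be the set of points $x+i\eta$ with $\eta\le\eta_0$ dyadic and $x\in\eta\mathbb Z\cap[-1,5]$.

Suppose that $z\in\mathcal D$ and $w(z)\le s$, where $s\ge2$. If $c$ is the nearest point of $Z$, the definition of $w$ gives
$$s^{-C}n^{-1/(\alpha_c+1)}\le\eta\le|z-c|\le s^Cn^{-1/(\alpha_c+1)}.$$
There are at most $s^{C'}$ such points. Hence $\sum_{z\in\mathcal D}e^{-w(z)^2}\le C$, uniformly in $n$.

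For $z=x+i\eta\in\mathcal D$, put
$$Y_z(\zeta)=\eta Y(x+\eta\zeta),\qquad \xi_j=\frac{x_j-x}\eta,\qquad N_z=1+\sup_{|\zeta|\le8}(\operatorname{Im}\zeta)^2|Y_z(\zeta)| .$$
For real $f\in C_c^\infty(-1,1)$, expanding $Y_z^2$ at its poles gives
$$\mathcal L_z(f):=-\frac1{2\pi}\big\langle\operatorname{Im}Y_z^2(\cdot+i0),f\big\rangle=\frac12\sum_{i,j}\frac{f(\xi_i)-f(\xi_j)}{\xi_i-\xi_j}-n\eta\sum_iV'(x_i)f(\xi_i).$$
The diagonal quotients are interpreted as $f'(\xi_i)$. Fix functions $f^{(m)}$, $m\ge1$, of $C^1$ norm at most one, whose span is dense in $C_c^\infty(-1,1)$.

**Lemma 4.** There is a function $\Xi\ge1$ of the configuration, with $\mathbb P(\Xi>u)\le Ce^{-cu^2}$, such that for all $z\in\mathcal D$ and all $m$,
$$|\mathcal L_z(f^{(m)})|\le C_m\big(N_z+\Xi w(z)\big)\big(\Xi w(z)+\log N_z\big).\tag{3}$$

*Proof.* Testing $\operatorname{Im}Y_z(\cdot+i0)$ against a bump function shows that at most $CN_z$ of the $\xi_j$ lie in $[-4,4]$. Subtract their poles from $Y_z$. By (A), the remainder and its derivative are $O(N_z)$ on $[-2,2]$. This remainder is the force exerted by the potential and all the other particles.

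For $|s|\le\frac12$, apply the diffeomorphism $\xi\mapsto\xi+sf^{(m)}(\xi)$ to every particle. Let $e^\Psi$ be the resulting ratio of densities times the Jacobian, so that $\mathbb Ee^\Psi=1$. Taylor's formula and the preceding bounds give
$$\Psi=\beta s\,\mathcal L_z(f^{(m)})+O(|s|N_z+s^2N_z^2).$$

Let $\Xi\ge1$ be the least number such that $\Psi\le\Xi^2w(z)^2+m+l$ for all $z$, all $m$ and all $s=\pm2^{-l}$, $l\ge1$. Markov's inequality and a union bound give the tail estimate. To get (3), choose $s$ with the sign of $\mathcal L_z(f^{(m)})$ and with $|s|$ comparable to $\Xi w/(N_z+\Xi w)$. ∎

### 3.2. Deterministic stability

**Lemma 5.** On $\mathcal A_n$ we have $M:=\sup_{\eta>0}\eta|g(z)|/w(z)\le C\Xi$.

*Proof.* Otherwise there is a sequence of configurations in $\mathcal A_n$ with $M/\Xi\to\infty$. Since $M\le Cn$, necessarily $n\to\infty$. We pass to subsequences freely.

*Step 1: the macroscopic scale.* Let $\hat g_n=g/(Mn^\varepsilon)$. By (2) and (A), these functions are locally bounded on $\mathbb C\setminus[0,4]$. By the maximum principle they are uniformly $O(|z|^{-2})$ at infinity. A limit $\hat g$ satisfies $|\hat g|\le(pr)^\varepsilon/\eta$. We claim that $\hat g=0$.

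On $\mathcal A_n$ we have $g/n\to0$ off the real line, so we may assume $Mn^\varepsilon\le n$. At height $\eta_0$ we have $N_z\le Cn$, so the right side of (3) is $o(Mn^{1+\varepsilon})$. Also
$$\frac{Y^2-n^2y^2}{Mn^{1+\varepsilon}}=(2y+g/n)\hat g_n\to2y\hat g .$$
As $y^2$ is real on $\mathbb R$, (B) shows that $y\hat g$ continues analytically across $[0,4]$. Thus $\sqrt{z(z-4)}\,\hat g$ is rational, vanishes at infinity, and has poles only in $Z$. The bound $\hat g(c+i\eta)=o(1/\eta)$ for $c\in Z$ excludes these poles. Hence $\hat g=0$.

*Step 2: blow-up.* Choose points at which $\eta|g|\ge Mw/2$. By Step 1 they approach $[0,4]$. Choose $z=x+i\eta\in\mathcal D$ within bounded hyperbolic distance of them, and set
$$A=Mw(z),\qquad B=n\eta p(z),\qquad G_n(\zeta)=\frac{\eta\, g(x+\eta\zeta)}A,\qquad P_n(\zeta)=\frac{y(x+\eta\zeta)}{p(z)} .$$
Then $Y_z=AG_n+BP_n$ and $A\to\infty$. By (2), $G_n$ converges in the upper half-plane to some $G\not\equiv0$ with
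$$|G(\zeta)|\le\frac1{\operatorname{Im}\zeta}\Big(\frac{1+|\zeta|^2}{\operatorname{Im}\zeta}\Big)^\theta .\tag{4}$$
Also $A/(A+B)\to a\in[0,1]$ and $P_n\to P$. If $\operatorname{dist}(x,Z)/\eta\to\infty$, then $P$ is a nonzero constant. Otherwise, after a real translation, $P$ is a nonzero multiple of $\zeta^{\alpha_c}$ for some $c\in Z$.

At the grid points $z+j\eta$, for each fixed $j$, we have $N=O(A+B)$ and $\Xi w=o(A)$. Moreover $B\le Cw(z)^{1/\varepsilon}$, so $\log(A+B)=o(A)$. The right side of (3) at these points is therefore $o(A(A+B))$. By (B),
$$R:=\lim\frac{Y_z^2-B^2P_n^2}{A(A+B)}=G\,\big(2(1-a)P+aG\big)$$
extends to a real entire function. By (4) and (A), it is a polynomial. We now reach a contradiction in each case.

*Case 1: $a=1$, or $P$ is constant.* Then $R(is)\to0$ as $s\to\infty$, so $R=0$. Since $G(is)\to0$, this forces $G=0$.

*Case 2: $a=0$ and $P$ is not constant.* Then $B\to\infty$, so the second term of $w$ is negligible. Hence $|G(is)|\le Cs^{-1+\varepsilon(\alpha_c+1)}$ for all $s>0$. But $G=R/(2P)$ is a finite sum of powers with exponents in $\frac12\mathbb Z$, while $0<\varepsilon(\alpha_c+1)<\frac12$. So $G=0$.

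*Case 3: $0<a<1$ and $P$ is not constant.* Rename $aG$ as $G$ and $(1-a)P$ as $P$. Put
$$S=P+G=\lim Y_z/(A+B).$$
Then $S^2$ is a real polynomial. So $S$ is continuous up to $\mathbb R$, and it is real on a neighborhood in $\mathbb R$ of any point where $\operatorname{Re}S\ne0$. Also $\operatorname{Im}S\le0$ on $\mathbb R$, because $\operatorname{Im}Y_z(\cdot+i0)=-\pi\sum_j\delta_{\xi_j}$.

Let $U$ be the imaginary part of a primitive of $G$. It is harmonic, nonconstant and $C^1$ up to $\mathbb R$, with gradient $(\operatorname{Im}G,\operatorname{Re}G)$.

The function $U$ has no global extremum at a real point $\xi$ near which $P$ is purely imaginary. Indeed, Hopf's lemma would give $\operatorname{Re}S(\xi)=\operatorname{Re}G(\xi)\ne0$. Then $S$ would be real near $\xi$. The derivative of $U$ along $\mathbb R$ would be $-\operatorname{Im}P=|P|$ there, so $U$ would be strictly increasing through $\xi$.

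Near infinity, $G/P$ is a real power series in $1/\zeta$. Suppose $c$ is an interior zero. Then (4) gives $G=i\tau/\zeta+O(|\zeta|^{-2})$ with $\tau$ real. So $U$ has a limit in $[-\infty,\infty]$ at infinity, and therefore has a global extremum on $\mathbb R$. This is impossible, since $P$ is imaginary on all of $\mathbb R$.

Suppose $c$ is an endpoint, which by reflection we take to be the left one. Then $P$ is a positive multiple of $(-\zeta)^{\alpha_c}$, and (4) gives $G=O(|\zeta|^{-3/2})$. Normalize $U(\infty)=0$. There is no global extremum on $(0,\infty)$. On $(-\infty,0]$ the derivative of $U$ is $\operatorname{Im}S\le0$, so $U\le0$ there. Hence $U$ has a negative global minimum, with a leftmost minimum point $\xi\le0$. Hopf's lemma gives $\operatorname{Re}S(\xi)\ge\operatorname{Re}G(\xi)>0$. So $S$ is real near $\xi$, and $U$ is constant just to the left of $\xi$. This is a contradiction. ∎

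### 3.3. Proof of Proposition 3

Since $w(ih^2)\le C$, Lemma 5 and (2) give, on $\mathcal A_n$,
$$\Big|\int\frac{d\nu_n(t)}{\zeta-t}\Big|\le\frac{C\Xi}{\operatorname{Im}\zeta}\Big(\frac{1+|\zeta|^2}{\operatorname{Im}\zeta}\Big)^\theta .$$
For $I\subset[-X,X]$, bound $\mathbf 1_I$ above and below by smooth functions $f$ with transitions of width $\eta_*=X^{-\alpha}$. The transition regions have $\rho_n$-mass $O(1)$.

Let $\chi$ be a cutoff equal to one on $[-1,1]$ and supported in $[-2,2]$. Extend $f$ by
$$\tilde f(t+i\eta)=f(t)\chi(\eta/X)+i\eta f'(t)\chi(\eta/\eta_*).$$
For $\eta>0$,
$$|\bar\partial\tilde f|\le C\big(\eta|f''|\mathbf 1_{\eta\le2\eta_*}+|f'|\mathbf 1_{\eta_*\le\eta\le2X}+X^{-1}|f|\mathbf 1_{X\le\eta\le2X}\big).$$
The Cauchy–Pompeiu formula gives
$$\Big|\int f\,d\nu_n\Big|\le C\Xi(X^2/\eta_*)^\theta\le C\Xi X^{1/4}.$$
Thus $M_n\le C\Xi$ on $\mathcal A_n$. ∎

## 4. The lowest particle

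**Proposition 6.** As $t\to\infty$, both $\limsup_n\mathbb P(\Lambda^n_1<-t)$ and $\liminf_n\mathbb P(\Lambda^n_1<-t)$ are of the form $\exp(-(\beta+o(1))\phi_*(-t))$.

*Proof.* Regard the particles as unordered. Given $n-1$ of them, let $\nu'$ be their counting measure minus $\rho_n$. The remaining particle has density proportional to $e^{\beta(v-\phi_n)}$, where
$$v(s)=\int\log\frac{|s-x|}{|i-x|}\,d\nu'(x).$$
Call the $n-1$ particles *$u$-good* if $\nu'$ satisfies (1) with constant $u\ge1$. In that case
$$v(s)\le Cu\langle s\rangle^{1/3}+C(s+1)_+^\alpha,\qquad\Big|\int_s^{s+1}v\,\Big|\le Cu\langle s\rangle^{1/3}.\tag{5}$$
For the first bound, replace $|s-x|$ by $1\vee|s-x|$. This increases the particle sum and changes the $\rho_n$-integral by $O((s+1)_+^\alpha)$. For the second, average the kernel over $[s,s+1]$. In both cases the resulting kernel $K$ satisfies
$$\int|K'(x)|\langle x\rangle^{1/4}dx\le C\langle s\rangle^{1/4}\log(2+|s|),$$
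and integration by parts gives (5).

Let $N_u(J)$ count the particles in $J$ whose removal leaves a $u$-good configuration. By exchangeability,
$$\mathbb EN_u(J)=n\,\mathbb E\bigg[\mathbf 1_{u\text{-good}}\frac{\int_Je^{\beta(v-\phi_n)}}{\int_{\mathbb R}e^{\beta(v-\phi_n)}}\bigg].$$

For the upper bound, compare $J=[-d_nh^{-2},-t]$ with $[0,1]$. We have $N_u([0,1])\le Cu$, and $\int_0^1e^{\beta v}\ge e^{-Cu}$ by (5) and Jensen's inequality. With Proposition 3 this yields
$$\limsup_n\mathbb P(\Lambda^n_1<-t)\le Ce^{-cu^2}+Cu\int_t^\infty e^{Cus^{1/3}-\beta\phi_*(-s)}\,ds .$$
Take $u=t^{\alpha+1/2}$.

For the lower bound, fix $u$ with $\mathbb P(M_n\le u-1)\ge\frac12$ for large $n$. Since $\alpha>\frac14$, there is a fixed interval $[s_0,s_0+1]$ that contains a particle on this event. Compare it with $J=[-t-1,-t)$. By (5) and Jensen's inequality,
$$\liminf_n\mathbb EN_u(J)\ge c\,e^{-Ct^{1/3}-\beta\phi_*(-t-1)}.$$
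Since $N_u(J)\le Ct^{1/4}$, the lower bound follows. ∎

## 5. The limiting point process

For a nondecreasing real sequence $\omega$, put $\nu_\omega=\sum_j\delta_{\omega_j}-\rho$. Call $\omega$ *admissible* if $\nu_\omega(-\infty,t]=O(\langle t\rangle^{1/4})$.

Whenever $\nu_\omega(-\infty,t]=O(\langle t\rangle^{1/2})$, define $\nu_\omega^{>m}=\sum_{j>m}\delta_{\omega_j}-\rho$ and
$$U_{m,\omega}(s)=\phi_*(s)-\lim_{R\to\infty}\int_{t\le R}\log\frac{|s-t|}{|i-t|}\,d\nu^{>m}_\omega(t),$$
$$Q_{m,\omega}(t_1,\dots,t_m)=\prod_{i<j}(t_j-t_i)_+^\beta\ \prod_ie^{-\beta U_{m,\omega}(t_i)}\mathbf 1_{t_i<\omega_{m+1}} .$$
The limit exists by integration by parts. The function $Q_{m,\omega}$ is integrable, because $U_{m,\omega}(s)=\phi_*(s)+O(|s|)$ as $s\to-\infty$.

A *Gibbs state* is a law on admissible sequences under which, for every $m$, the conditional density of $(\omega_j)_{j\le m}$ given the other coordinates is proportional to $Q_{m,\omega}$. In particular, its points are almost surely distinct.

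**Theorem 7.** For each β and $k$ there is exactly one Gibbs state. Under (H), $(\Lambda^n_i)_i$ converges to it in finite-dimensional distributions.

*Proof.* **Limit points are Gibbs states.** By Propositions 3 and 6, $M_n$ and each $\Lambda_i^n$ are tight. Along a subsequence, realize their joint convergence almost surely. The limit $\Lambda$ is admissible by (1).

At finite $n$, the conditional density of the first $m$ particles is given by the formula for $Q$, with $\phi_n,\rho_n$ in place of $\phi_*,\rho$. For bounded $s$, the part of the integral in $U$ beyond $R$ is $O(M_nR^{-3/4})$. So the factors $e^{-\beta U}$ converge locally uniformly. Consequently the conditional laws, further conditioned on $t_1>-L$, converge in total variation whenever $\Lambda_1>-L$. The conditional expectation identity on the event $\{\Lambda_1^n>-L\}$ thus passes to the limit, for all but countably many $L$. Let $L\to\infty$.

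**Uniqueness.** Define $\gamma_j$ by $\rho[0,\gamma_j]=j$, and put
$$\Omega_L=\{\omega:|\omega_j-\gamma_j|\le L\gamma_j^{1/4-\alpha}\text{ for all }j\}.$$
These sets increase to the set of admissible sequences, and $|\nu_\omega(-\infty,t]|\le C_L\langle t\rangle^{1/4}$ on $\Omega_L$. Fix $L$. For small $\delta>0$, consider the increasing diffeomorphism
$$\Phi(t)=t+\frac\delta{1+t^{2k}} .$$
It moves $\omega_j$ by an amount comparable to $\delta\gamma_j^{1/2-\alpha}$. So for $m$ large, depending on $\delta$ and $L$,
$$\Phi(\omega_j)\ge\omega'_j\qquad\text{for all }j>m\text{ and }\omega,\omega'\in\Omega_L .\tag{6}$$
Let $B\subset\mathbb R^m$ be the box given by the first $m$ constraints of $\Omega_L$. Let $\pi_\omega$ and $\tilde\pi_\omega$ be the probability measures with densities proportional to $Q_{m,\omega}\mathbf 1_B$ and $Q_{m,\Phi\omega}\mathbf 1_{\Phi B}$.

*Claim 1: $\tilde\pi_\omega$ stochastically dominates $\pi_{\omega'}$, for all $\omega,\omega'\in\Omega_L$.*

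By [P], a probability density $F_1$ on $\mathbb R^m$ dominates another, $F_2$, if $F_1(s\vee t)F_2(s\wedge t)\ge F_1(s)F_2(t)$ for all $s,t$. We check this factor by factor. It holds for $(t_j-t_i)_+^\beta$, which is a log-concave function of a difference. It holds for the indicators, by (6) and $\Phi(t)\ge t$. It holds for the remaining factors because, by (6),
$$(U_{m,\omega'}-U_{m,\Phi\omega})'(s)=\sum_{j>m}\Big(\frac1{\omega'_j-s}-\frac1{\Phi(\omega_j)-s}\Big)\ge0\qquad(s<\omega'_{m+1}).$$

*Claim 2: the total variation distance between $\tilde\pi_\omega$ and $\Phi_*\pi_\omega$ is at most $C_L\delta$, uniformly in $m$.*

Let
$$D(s,t)=\log\frac{\Phi(s)-\Phi(t)}{s-t}.$$
The poles of $\Phi$ are simple and nonreal. Partial fractions give, for $a,a'\in\{0,1\}$,
$$|\partial_s^a\partial_t^{a'}D|\le C\delta\langle s\rangle^{-1-a}\langle t\rangle^{-1-a'}.\tag{7}$$

The density of $\Phi_*\rho-\rho$ is $O(\langle t\rangle^{-1/2})$. We have the identity
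$$\tilde\phi(z):=\phi_*(z)-\int\log\frac{|z-t|}{|i-t|}\,d(\Phi_*\rho-\rho)(t)=\sum_{\zeta:\,\Phi(\zeta)=z}\phi_*(\zeta)+\text{const}.$$
To see this, note that $\prod_{\Phi(\zeta)=z}(t-\zeta)$ is a constant multiple of $(\Phi(t)-z)(1+t^{2k})$. So both sides have Laplacian $-2\pi\Phi_*\rho$. As $z\to\infty$, one root $\zeta$ is $z+O(|z|^{-2k})$, and the others tend to the poles of $\Phi$. The difference of the two sides is therefore harmonic and $O(|z|^{1/2}\log|z|)$, hence constant.

For real $s$, it follows that $\psi(s):=\tilde\phi(\Phi(s))-\phi_*(s)$ equals a constant plus $\sum\phi_*(\zeta(s))$. The sum is over the $2k$ solutions of
$$1+\zeta^{2k}=\frac{\delta}{\Phi(s)-\zeta}$$
near the poles. Implicit differentiation gives
$$|\psi'(s)|\le C\delta\langle s\rangle^{-2}.\tag{8}$$

By the definitions,
$$U_{m,\Phi\omega}(\Phi(s))-U_{m,\omega}(s)=\psi(s)-\int D(s,t)\,d\nu_\omega^{>m}(t)+\text{const}.$$
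For ordered $\mathbf t\in B$, put
$$e^{J(\mathbf t)}=\frac{Q_{m,\Phi\omega}(\Phi\mathbf t)}{Q_{m,\omega}(\mathbf t)}\prod_i\Phi'(t_i).$$
Complete two such vectors $\mathbf t,\mathbf t'$ by $(\omega_j)_{j>m}$, and let $\nu,\nu'$ be the corresponding signed measures. Then
$$J(\mathbf t)-J(\mathbf t')=\frac\beta2\iint D\;d(\nu-\nu')\,d(\nu+\nu')+\int\Big[\big(1-\tfrac\beta2\big)\log\Phi'-\beta\psi\Big]d(\nu-\nu').$$
Integrate by parts in each variable. By (7), (8) and $\int\langle t\rangle^{-2+1/4}dt<\infty$, this difference is $O_L(\delta)$. Claim 2 follows.

*Conclusion.* Let $F$ be a bounded, increasing, Lipschitz function of finitely many coordinates. For $m$ large, the two claims give
$$\pi_{\omega'}(F)\le\pi_\omega(F)+C_{F,L}\,\delta\qquad(\omega,\omega'\in\Omega_L).$$
Let $\mathbb P,\mathbb P'$ be Gibbs states, and take $L$ so large that both charge $\Omega_L$. Integrate over $\omega\sim\mathbb P(\cdot\,|\,\Omega_L)$ and $\omega'\sim\mathbb P'(\cdot\,|\,\Omega_L)$ to get
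$$\mathbb E'[F\,|\,\Omega_L]\le\mathbb E[F\,|\,\Omega_L]+C_{F,L}\,\delta.$$
Let $\delta\to0$ and then $L\to\infty$. By symmetry $\mathbb EF=\mathbb E'F$, and such functions $F$ determine the law. ∎

Theorem 7 and Proposition 6 prove the eigenvalue convergence in Theorem 1, and part (d).

## 6. Convergence of projections

Let $\Gamma_i$ be independent Gamma variables with shape $\beta/2$ and mean one, independent of the particles. The spectral measure of $H_n$ is proportional to $\sigma_n=\sum_{i\le n}\Gamma_i\delta_{\Lambda_i^n}$. Put $\sigma=\sum_i\Gamma_i\delta_{\Lambda_i}$, where $\Lambda$ is sampled from the Gibbs state.

By Borel–Cantelli there is an almost surely finite $C_\Gamma$ with two properties:

- $\Gamma_i\le C_\Gamma\, i$ for all $i$;
- for every $J$, each run of at least $C_\Gamma\log(2J)$ consecutive indices in $[1,J]$ contains one with $\Gamma_i\ge1$.

Apply Skorokhod's theorem to $(\Lambda^n,M_n,\mathbf 1_{\mathcal A_n},\Gamma,C_\Gamma)$. Every subsequence then has a further subsequence, realized so that almost surely
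$$\Lambda^n_i\to\Lambda_i,\quad\Gamma^n_i\to\Gamma_i,\quad\sup_n(M_n+C_{\Gamma^n})<\infty,\quad\mathcal A_n\text{ holds eventually}.\tag{9}$$
Fix such a realization. Constants may now depend on it. By (1), $\Lambda_i^n\ge c\,i^{1/(\alpha+1)}-C$.

Identify $F\in L^2(\sigma)$ with $(\sqrt{\Gamma_i}F(\Lambda_i))_i\in\ell^2$. Do the same for $\sigma_n$, padding with zeros. Let $\Pi^n_X$ be the projection of $\ell^2$ onto the polynomials of degree less than $\lfloor X/h\rfloor$ in $L^2(\sigma_n)$. The eigenvector entries of a Jacobi matrix are the weighted values of its orthonormal polynomials, so
$$\Pi_X^n(i,j)=\int_0^{h\lfloor X/h\rfloor}f_{n,i}f_{n,j}.$$

Let $\mathcal F_X$ be the set of functions
$$F(z)=\int\chi(x)\cos(x\sqrt z)\,dx,\qquad\chi\in C_c^\infty(-X,X)\text{ even}.$$
Let $\mathcal B_X$ be its closure in $L^2(\sigma)$, and let $\Pi_X$ be the projection onto $\mathcal B_X$.

**Proposition 8.** Under (9), $\Pi^n_X\to\Pi_X$ strongly for all but countably many $X$.

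*Proof.* *Step 1: every $F\in\mathcal F_X$ is a norm limit of vectors in the ranges of $\Pi_X^n$.*

With $\mathsf T_j$ the Chebyshev polynomials, set
$$P_n(z)=(1-h^2z/5)^{\lfloor\epsilon/h\rfloor}\;h\sum_{j\in\mathbb Z}\chi(jh)\,\mathsf T_{|j|}(1-h^2z/2).$$
For small fixed $\epsilon>0$ and large $n$, its degree is less than $\lfloor X/h\rfloor$. Also $P_n\to F$ locally uniformly.

On $0\le h^2z\le4$ we have $|\mathsf T_{|j|}|\le1$. On $4\le h^2z\le4+d_n$ we have $|\mathsf T_{|j|}|\le e^{X\sqrt{d_n}/h}$, which the first factor absorbs. The second difference in $j$ multiplies $\mathsf T_{|j|}(1-h^2z/2)$ by $-h^2z$. Summation by parts therefore gives $|P_n(z)|\le C_r\langle z\rangle^{-r}$ on the support of $\sigma_n$, for every $r$. Dominated convergence in $\ell^2$ completes the step.

*Step 2: weak limits of bounded vectors in these ranges lie in $\mathcal B_{X'}$ for every $X'>X$.*

Suppose $\deg P_n\le X/h$ and $\|P_n\|_{L^2(\sigma_n)}\le1$. For small $\epsilon$ and large $A$, let
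$$E=[0,4]\setminus\bigcup_{c\in Z\setminus\{0\}}(c-\epsilon,c+\epsilon),\qquad E_n=A+h^{-2}E .$$
For large $n$ we have $\rho_n(t)\ge c_\epsilon t^\alpha$ on $E_n$.

Parametrize each component of $E_n$ affinely by $\cos\vartheta$, $0\le\vartheta\le\pi$. Each $\vartheta$-interval of length $h/(2X)$ covers some interval $[t,t+c_1]$ with $t\ge A$, where $c_1>0$ depends only on $X$ and $\epsilon$. By (1), this interval contains at least $c_1c_\epsilon t^\alpha-Ct^{1/4}$ particles. Their indices are consecutive and at most $Ct^{\alpha+1}$. If $A$ is large, one of them has weight at least one, and $|P_n|\le1$ at that particle.

Bernstein's inequality for trigonometric polynomials now gives $\max|P_n|\le1+\frac12\max|P_n|$ on each component. Hence $|P_n|\le2$ on $E_n$.

Let $g_E$ be the Green function of $\mathbb C\setminus E$ with pole at infinity. By the Bernstein–Walsh inequality,
$$|P_n(z)|\le2\exp\big(Xh^{-1}g_E(h^2(z-A))\big).$$
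The function $g_E(-\zeta^2)$ is harmonic in a small half-disc $\operatorname{Re}\zeta>0$ and vanishes on its diameter. By reflection it equals $a_\epsilon\operatorname{Re}\zeta+O(|\zeta|^2)$. As $\epsilon\downarrow0$, the sets $E$ increase to $[0,4]$ minus a finite set, so $g_E\downarrow g_{[0,4]}$. Since $g_{[0,4]}(-t)\sim\sqrt t$, we get $a_\epsilon\to1$.

Thus a subsequence of $P_n$ converges locally uniformly to an entire function $F\in L^2(\sigma)$, which represents the weak limit. The function $F(s^2)$ is bounded on $\mathbb R$ and has exponential type at most $X$.

Choose $F_0\in\mathcal F_1$ with $F_0(0)=1$. By the Paley–Wiener theorem, $F(z)F_0(\tau z)\in\mathcal F_{X'}$ for small $\tau>0$. These functions converge to $F$ in $L^2(\sigma)$ as $\tau\to0$, which completes the step.

*Step 3.* For all but countably many $X$ we have $\mathcal B_X=\bigcap_{X'>X}\mathcal B_{X'}$. Fix such an $X$. If $v\in\mathcal B_X$, then $\Pi^n_Xv\to v$ by Step 1. If $v\perp\mathcal B_X$, then $\|\Pi_X^nv\|^2=\langle v,\Pi^n_Xv\rangle\to0$ by Step 2. ∎

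## 7. The limit operator

**Proposition 9.** Almost surely, $\sigma$ determines an operator $\mathcal H_{\beta,k}$ as in Theorem 1(b) or (c). Its eigenvalues are $\Lambda_i$, and it has an orthonormal eigenbasis $(f_i)$ with the following properties.

1. $\Pi_X(i,j)=\int_0^Xf_if_j$ for all $X,i,j$.
2. On $(0,\infty)$ the $f_i$ are $C^1$ with isolated zeros, and $f_1>0$.
3. $(f_1'f_2-f_1f_2')(x)=(\Lambda_2-\Lambda_1)\int_0^xf_1f_2$.

*Proof for $k=0$.* Take the Gaussian ensemble. By [RRV, Theorem 5.1 and §6], its eigenvalues and eigenvectors converge in law, up to signs, to those of $\mathrm{SAO}_\beta$. Include the eigenvectors in the Skorokhod representation (9). Proposition 8 gives property 1 for a dense set of $X$, and then for all $X$ by monotonicity and continuity.

Put $Q(x)=x^2/2+2\beta^{-1/2}W(x)$. The eigenvalue equation is a first-order linear system with continuous coefficients for the pair $(f,\,f'-Qf)$, with $f(0)=0$. This gives property 3, and shows that the eigenfunctions are $C^1$ with simple zeros. As a limit of positive vectors, $f_1$ is nonnegative, and hence positive on $(0,\infty)$.

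Properties 1 and 2 show that $(f_i)$ is a function of $\sigma$. The law of $\sigma$ does not depend on $V$, by Theorem 7.

*Proof for $k\ge1$.* Put $p=2k+1$ and
$$e(x,\lambda)=\lambda^{-p/2}\mathsf s(x\sqrt\lambda),\qquad\mathsf s(t)=\sqrt{\pi t/2}\,J_\alpha(t).$$
The function $e$ is entire in $\lambda$, is of order $x^p$ at $x=0$, and solves $-e''+Q_0e=\lambda e$, where $Q_0(x)=2k(2k+1)/x^2$. The function $\mathsf s$ and all its derivatives are bounded on $\mathbb R$.

The Hankel transform $\hat f(\lambda)=\int f(x)e(x,\lambda)\,dx$ is unitary from $L^2(\mathbb R_+)$ to $L^2(\rho)$. By the Paley–Wiener theorem for radial functions on $\mathbb R^{4k+3}$, the set $\mathcal F_X$ consists exactly of the transforms of the functions $x^p\chi(x)$ with $\chi\in C_c^\infty(-X,X)$ even.

*The kernel.* We claim that the limit
$$K(x,y)=\lim_{R\to\infty}\int_{\lambda\le R}e(x,\lambda)e(y,\lambda)\,d(\sigma-\rho)(\lambda)\tag{10}$$
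exists almost surely in $C^2([0,X]^2)$, for every $X$. On this square, for $\lambda\ge1$ and $0\le r\le3$,
$$\|e\otimes e\|_{C^r}\le C\lambda^{r/2-p},\qquad\|\partial_\lambda(e\otimes e)\|_{C^2}\le C\lambda^{1/2-p}.$$
Write $\sigma-\rho=\nu_\Lambda+\sum_i(\Gamma_i-1)\delta_{\Lambda_i}$. The contribution of $\nu_\Lambda$ converges by integration by parts.

Given $\Lambda$, the second contribution is a series of independent centered terms. The squared $C^{9/4}$ norms of its coefficients have sum at most $C\sum_i\langle\Lambda_i\rangle^{9/4-2p}$. This is finite, because $\frac94-2p+\alpha=\frac74-p<-1$. The Marcinkiewicz–Zygmund inequality and Kolmogorov's criterion give convergence in $C^2$ in probability. Independence of the terms upgrades this to almost sure convergence.

The kernel is symmetric, and it satisfies
$$K(x,0)=K_y(x,0)=0,\qquad K_{xx}-Q_0(x)K=K_{yy}-Q_0(y)K.$$
For $f\in L^2(0,X)$, (10) gives
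$$\int|\hat f|^2d\sigma=\langle f,(I+K)f\rangle .\tag{11}$$
A nonzero entire function of order at most $\frac12$ cannot vanish at all the $\Lambda_i$, by Jensen's formula. Since $K$ is compact, $I+K$ is therefore positive and invertible on each $L^2(0,X)$. In particular $\mathcal B_X=\{\hat f:f\in L^2(0,X)\}$.

*The Gelfand–Levitan equation.* Define $L$ and $q$ by
$$L(x,y)+K(x,y)+\int_0^xL(x,t)K(t,y)\,dt=0,\qquad q(x)=2\frac d{dx}L(x,x).\tag{12}$$
The solution $L$ exists and is unique. Rescaling $[0,x]$ to $[0,1]$, and then using the equation itself, shows that $L$ is $C^2$ and that $L(x,0)=L_y(x,0)=0$. Thus $q\in C^1[0,\infty)$.

Apply $\partial_x^2-\partial_y^2-Q_0(x)-q(x)+Q_0(y)$ to the integral equation and integrate by parts twice. The result says that
$$L_{xx}-L_{yy}-\big(Q_0(x)+q(x)-Q_0(y)\big)L$$
solves the homogeneous integral equation, so it vanishes. Two more integrations by parts show that
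$$\tilde e(x,\lambda)=e(x,\lambda)+\int_0^xL(x,t)e(t,\lambda)\,dt$$
solves $-\tilde e''+(Q_0+q)\tilde e=\lambda\tilde e$. Put $f_i=\sqrt{\Gamma_i}\,\tilde e(\cdot,\Lambda_i)$. Near zero, $f_i$ is asymptotic to a positive multiple of $x^p$.

*Unitarity.* Regard $L$ as a Volterra operator on $L^2(0,X)$. By (12), the kernel of $(I+L)(I+K)(I+L^*)-I$ is supported in $\{y\ge x\}$. It is also symmetric, so it is zero. Since $I+L^*$ is invertible, (11) shows that $f\mapsto(\int ff_i)_i$ maps $L^2(0,X)$ isometrically onto $\mathcal B_X$.

The union of the $\mathcal B_X$ is dense in $L^2(\sigma)$. Indeed, taking $\chi$ to be smooth truncations of a Gaussian shows that its closure contains $e^{-\tau z}$ for every $\tau>0$. These functions are total, by uniqueness of the Laplace transform. Hence $(f_i)$ is an orthonormal basis, and property 1 holds.

The self-adjoint operator $\mathcal H_{\beta,k}=\sum_i\Lambda_if_i\otimes f_i$ extends $-d^2/dx^2+Q_0+q$ on $C_c^\infty(0,\infty)$. This differential operator is therefore bounded below, and so it is limit point at infinity [Ha]. It is limit point at zero because $Q_0+q\ge\frac34x^{-2}$ near zero. So $\mathcal H_{\beta,k}$ is its closure. The ground state has no zero in $(0,\infty)$ by Sturm theory. The remaining assertions follow from the differential equation. ∎

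## 8. Convergence of eigenvectors

Fix a realization satisfying (9). Propositions 8 and 9 give
$$\int_0^xf_{n,i}f_{n,j}\to\int_0^xf_if_j\quad\text{locally uniformly in }x.\tag{13}$$
Uniformity follows by polarization, from monotonicity in $x$ and continuity of the limit. It remains to rule out rapid oscillation of the eigenvectors.

Let $-b_j<0$ be the off-diagonal entries of $h^2H_n$. The spectrum of this matrix lies in $[-d_n,4+d_n]$. Subtracting its quadratic form at the constant vector on a block from its form at the alternating vector gives, for every bounded interval $J$,
$$\limsup_n\ h\sum_{jh\in J}b_j\le|J| .\tag{14}$$

Let $u_j$ and $v_j$ be the values of $f_{n,1}$ and $f_{n,2}$ on the $j$th cell. By Perron–Frobenius, $u_j>0$. Summing the eigenvalue equations gives
$$\frac{v_j}{u_j}-\frac{v_{j+1}}{u_{j+1}}=(\Lambda_2^n-\Lambda_1^n)\,\frac h{b_ju_ju_{j+1}}\int_0^{jh}f_{n,1}f_{n,2}.\tag{15}$$

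The zeros of $x\mapsto\int_0^xf_1f_2$ are isolated in $(0,\infty)$. Work on a compact subinterval of $(0,\infty)$ containing none of them. By (13) and (15), the ratio $v_j/u_j$ is monotone there for large $n$. By (13), its $u_j^2$-weighted averages over subintervals converge to the $f_1^2$-weighted averages of $f_2/f_1$. So the ratio converges to $f_2/f_1$ locally uniformly in the interior.

Comparing (15) with property 3 of Proposition 9, we obtain, vaguely on that interior,
$$h\sum_j\frac{\delta_{jh}}{b_ju_ju_{j+1}}\to\frac{dx}{f_1(x)^2}.\tag{16}$$

Now put
$$s_j=\frac{u_j^2}{f_1(jh)^2},\qquad t_j=\frac{f_1(jh)f_1((j+1)h)}{b_ju_ju_{j+1}},\qquad\text{so that}\quad\sqrt{s_js_{j+1}}\;t_j\,b_j=1 .$$
On any smaller interval, the averages of $s_j$, $t_j$ and $b_j$ have upper limit at most one, by (13), (16) and (14). Let $\Theta(s)=s-1-\log s\ge0$. The logarithms cancel in
$$\tfrac12\Theta(s_j)+\tfrac12\Theta(s_{j+1})+\Theta(t_j)+\Theta(b_j),$$
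so the average of this nonnegative quantity tends to zero. Hence $s_j\to1$ in measure.

Thus $f_{n,1}\to f_1$ locally in measure on $\mathbb R_+$. Since all these functions have norm one, the convergence holds in $L^2$.

For general $i$, (13) now gives $\int_0^xf_1f_{n,i}\to\int_0^xf_1f_i$ for all $x$. The functions $f_1\mathbf 1_{[0,x]}$ are total in $L^2$, because $f_1>0$. So $f_{n,i}\to f_i$ weakly, and hence in norm.

We have shown that every subsequence has a further subsequence along which $(\Lambda_i^n,f_{n,i})_i$ converges in law to $(\Lambda_i,f_i)_i$. The limit is a function of $\sigma$, whose law depends only on β and $k$. So the full sequence converges in law, and Skorokhod's theorem provides the coupling in (a).

Finally, $\Lambda_i\to\infty$. For nonreal $z$, the resolvents $\sum_i(\Lambda_i^n-z)^{-1}f_{n,i}\otimes f_{n,i}$ therefore converge in norm to $(\mathcal H_{\beta,k}-z)^{-1}$. This completes the proof of Theorem 1. ∎
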